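\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}

\newcommand{\HH}{\mathbf{H}^3}
\newcommand{\T}{\mathcal{T}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dbar}{\overline{\partial}}

\title{A quantitative ending lamination theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K32; Secondary 30F40}
\keywords{Kleinian group, ending lamination, deformation space, curve graph}

\begin{document}

\begin{abstract}
A Kleinian surface group is determined by its end invariants. We shall show
that it is determined by them with an exponentially small error. If the end
invariants of two closed surface groups without parabolic elements agree to
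depth $n$ in the curve graph, as seen from a curve of bounded length, then the
two traces of that curve differ by at most $Ce^{-cn}$. The constants depend
only on the genus and the length bound. Consequently degenerate groups depend
H\"older continuously on their ending laminations, and the same is true on
every stratum of a Bers boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus at least two, and $AH(S)$ the
space of conjugacy classes of faithful discrete representations of $\pi_1(S)$
into $PSL_2\mathbf{C}$. The interior of $AH(S)$ consists of the quasi-Fuchsian
groups $Q(X,Y)$, which are parametrised by pairs of points of the Teichm\"uller
space $\T(S)$. A group on the frontier which has no parabolic elements also has
two end invariants, but at least one of them is an ending lamination. To
understand $AH(S)$ we need to know how a group depends on these invariants.

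Much is known on the qualitative side. Thurston's double limit theorem
\cite{Th2} gives a condition for a sequence to have a convergent subsequence.
Ohshika \cite{Oh} proved that a sequence diverges when its two end invariants
tend to maximal connected laminations with the same support, and
Brock--Bromberg--Canary--Lecuire \cite{BBCL} later characterised the sequences
of end invariants for which a subsequence converges. The ending lamination
theorem of Minsky \cite{Mi} and Brock--Canary--Minsky \cite{BCM} says that a
group is determined by its end invariants, and it follows that totally
degenerate groups depend on them continuously (Leininger--Schleimer \cite{LS};
see also \cite{AL,BBCM}). In these arguments a limit is produced by compactness
and identified by rigidity. They do not tell us how close two groups are when
their end invariants are close.

We shall answer this question here. The ending laminations form the Gromov
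boundary of the curve graph of $S$, and a point of $\T(S)$ determines a vertex
of this graph, namely a shortest curve. Thus two end invariants $\nu,\nu'$ have
a Gromov product $(\nu\cdot\nu')_\gamma$ with respect to any curve $\gamma$,
which measures for how long the geodesics from $\gamma$ to $\nu$ and to $\nu'$
stay together. Our main theorem, Theorem~\ref{main}, is as follows. Let
$\rho,\rho'\in AH(S)$ have no parabolic elements, and let $\gamma$ have length
at most $L$ for $\rho$. If the Gromov products at $\gamma$ of the two upper end
invariants and of the two lower ones are both at least $n$, and $n$ is large,
then
\[
 |\tr\rho(\gamma)-\tr\rho'(\gamma)|\le Ce^{-cn}.
\]
Here $c$ depends only on the genus, and $C$ only on the genus and $L$. The case
$n=\infty$ is the ending lamination theorem for these groups. For finite $n$ we
obtain a Cauchy criterion with a rate, and the H\"older continuity of
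degenerate groups as functions of their ending laminations.

Let us compare this with the exponential estimates which were known before.
The inflexibility theorems of McMullen \cite{Mc4} and Brock--Bromberg
\cite{BB2} say that a $K$--quasi-conformal deformation is exponentially close
to an isometry deep in the convex core. Their constants depend on $K$, and
McMullen's also on bounds for the injectivity radius. In our theorem there is
no $K$. The end invariants may be arbitrarily far apart in $\T(S)$, they may
have arbitrarily short curves and arbitrarily large subsurface projections, and
the two groups need not be quasi-conformally conjugate. For example, if the
shortest curves of $Y_1,Y_2,\dots$ form a quasi-geodesic ray in the curve
graph, then $Q(X,Y_k)$ converges exponentially fast, however large the
distances between consecutive $Y_k$ may be. The essential point is to show that
an arbitrarily long journey in $\T(S)$ has a bounded total effect on the group.

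The exponential rate cannot be improved (Proposition~\ref{sharp}). Some
restriction at groups with parabolic elements is also unavoidable, since the
dependence on end invariants is discontinuous there
(Kerckhoff--Thurston \cite{KT}, Brock \cite{Br1}). In a Bers slice we shall
nevertheless treat all boundary groups, proving the H\"older estimate once the
parabolic curves have been fixed (Theorem~\ref{bers}). We do not treat groups
having parabolic elements outside the closures of Bers slices, and we have not
made the constants explicit.

The estimate for quasi-Fuchsian groups, which is the substance of the paper, is
proved without model manifolds and without the ending lamination theorem.
Several of its ideas come from earlier work. The use of the Weitzenb\"ock
formula to make a deformation decay is due to Brock--Bromberg \cite{BB2},
following Hodgson--Kerckhoff \cite{HK}; we need a localised version which
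allows rank-one cusps. That pinching a short curve moves a group very little
goes back to McMullen \cite{Mc3}, and Lemma~\ref{contraction} is his
non-amenability argument \cite{Mc1,Mc2}. Decay estimates were applied to
skinning maps by Kent--Minsky \cite{KM} and Bromberg--Kent--Minsky \cite{BKM}.
Lemma~\ref{width} uses Thurston's interpolation of pleated surfaces, as
\cite{Oh} does, with a counting argument from \cite{BB2} and
Aougab--Patel--Taylor \cite{APT}. Our paths are built by an induction on
subsurfaces resembling the hierarchies of Masur--Minsky \cite{MM2}.

\section{Preliminaries}

The letters $c$ and $C$ denote positive constants which depend only on $S$ and
may change from line to line. Any further dependence is shown in brackets.

Let $U$ be $S$ or an essential subsurface of $S$, whose boundary we regard as
punctures. We write $\xi(U)$ for the complex dimension of $\T(U)$, and $d_\T$
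for the Teichm\"uller metric. A \emph{curve} is an isotopy class of essential
non-peripheral simple closed curves. When $\xi(U)\ge1$, the curves are the
vertices of the curve graph of $U$, two being adjacent when their intersection
number is the least possible. Its metric $d_U$ is Gromov hyperbolic \cite{MM1},
and its boundary is the space $\EL(U)$ of ending laminations \cite{Kl}.

Whenever a point of $\T(U)$ is used as a vertex, we mean a chosen shortest
curve on it. This defines convergence of points of $\T(U)$ to a point of
$\EL(U)$, and also the Gromov product $(\nu\cdot\nu')_o$ of
$\nu,\nu'\in\T(U)\cup\EL(U)$ at a curve $o$. We put $(\nu\cdot\nu')_o=\infty$
if $\nu=\nu'$. A geodesic joining two vertices stays at a distance from $o$
which is at least their Gromov product.

On a hyperbolic surface, $\iota$ denotes the minimum of $1$ and the injectivity
radius. This function is $1$--Lipschitz and changes by a bounded factor over a
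bounded distance. We shall use the following elementary facts about complete
hyperbolic structures of finite area on $U$.
\begin{enumerate}
\item[(H1)] There is a constant $L_0$ such that through every point there
passes an essential simple loop, possibly peripheral, of length at most $L_0$.
If $\xi(U)\ge1$, a shortest curve has length at most $L_0$, and any two
adjacent curves have length at most $L_0$ for some structure.
\item[(H2)] Two curves of length at most $L$ on the same surface are within
distance $C(L)$ in the curve graph.
\item[(H3)] If $\xi(U)\ge1$ and all peripheral loops through a point have
length at least $\epsilon$, then a non-peripheral simple loop of length at most
$C(\epsilon)$ passes through that point.
\item[(H4)] We have $\int\iota^{-1/2}dA\le C$ and
$\int_{\iota<\epsilon}\iota^{-1/2}dA\le C\epsilon^{1/2}$.
\end{enumerate}
We shall use Margulis' lemma in the following form. For each $L$ there is
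$\epsilon>0$ such that, in a Kleinian surface group, a non-trivial element
moving a point of $\HH$ less than $\epsilon$ commutes with every element moving
that point at most $L$.

Let $\widehat\T(S)$ be the augmented Teichm\"uller space, consisting of marked
Riemann surfaces with nodes. It is simply connected, and is divided into strata
according to the multicurve of nodes. The following is due to Abikoff
\cite{Ab}; see \cite{AL} for a much more general statement.

\begin{prop}\label{abikoff}
For $X\in\T(S)$, the map $Y\mapsto Q(X,Y)$ extends to $\widehat\T(S)$. The
group $Q(X,Y)$ is geometrically finite, and its parabolic elements correspond
to the powers of the nodes. Its region of discontinuity has an invariant
component $\Omega_X$ with quotient $X$. The other components are quasi-discs,
whose quotients are the components of $Y$. On each stratum the map is given by
quasi-conformal deformation, and it is continuous on $\widehat\T(S)$ for the
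topology of strong convergence.
\end{prop}

We fix a continuous lift of the quasi-Fuchsian representations to
$SL_2\mathbf{C}$. For each $X$ it extends over $\widehat\T(S)$, and traces
refer to this lift.

For $\Gamma=Q(X,Y)$ we put $N=\HH/\Gamma$. Let $\epsilon_0\le1$ be a constant
depending only on $S$, to be chosen after Lemma~\ref{points}. At each cusp we
take upper half-space coordinates $(z,t)$ in which the parabolic generator is
$z\mapsto z+\epsilon_0$. The regions $\{t>1\}$ give disjoint embedded cusp
neighbourhoods. Let $N_0$ be the complement of the smaller neighbourhoods
$\{t>4\}$, and $\HH_0$ its preimage in $\HH$. We denote the \emph{path} metrics
of $N_0$ and $\HH_0$ by $d_0$. The $d_0$--distance between two subsets of $\HH$
means that between their intersections with $\HH_0$.

For a simply connected invariant component of the region of discontinuity of a
surface group, the boundary component of the convex core facing it is a pleated
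surface. By Sullivan's theorem \cite{EM}, it is uniformly bi-Lipschitz to the
corresponding conformal boundary. The next proposition is Thurston's
interpolation \cite[Chapter~9]{Th1}. It is explained in \cite[Section~5]{Oh};
see also \cite{Ca}, and \cite[Section~4]{Br2} for the replacement of negatively
curved metrics by hyperbolic ones.

\begin{prop}\label{sweep}
For a quasi-Fuchsian group of type $U$ there is a proper homotopy $f_t$,
$0\le t\le1$, of maps from $U$ into the convex core, which goes from one
boundary component to the other. Each $f_t$ is $1$--Lipschitz for a hyperbolic
metric $g_t$ of finite area. The class of $g_t$ in $\T(U)$ is continuous in
$t$, and $g_0,g_1$ are the metrics of the two boundary components.
\end{prop}

We also need the following theorem of Brock--Bromberg \cite[Section~7]{BB2}.
Once it is known for quasi-Fuchsian groups, it passes to their algebraic
limits.

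\begin{prop}\label{bb}
If curves $\alpha,\beta$ on $S$ are represented in $N$ by loops of length at
most $L_0$, then the distance between these loops is at least
$c\,d_S(\alpha,\beta)-C$.
\end{prop}

Let $\g=\mathfrak{sl}_2\mathbf{C}$ be the space of holomorphic vector fields on
the sphere. Each $x\in\HH$ determines a round metric on the sphere, hence an
$L^2$--norm $|\cdot|_x$ on $\g$. This gives the usual metric on the flat bundle
$E=(\HH\times\g)/\Gamma$ over $N$. By the Weitzenb\"ock formula of
Matsushima--Murakami \cite{MaMu} (see \cite[Section~1]{HK}), every compactly
supported $E$--valued form $\eta$ of degree $0$ or $1$ satisfies
$\|\eta\|\le C(\|d\eta\|+\|d^*\eta\|)$ in the $L^2$--norm.

\begin{lem}\label{hodge}
Let $\eta$ be a smooth $E$--valued $1$--form on $N$ such that $\eta$ and
$d\eta$ are square integrable. Then $\eta=ds+\zeta$, where $s$ and $\zeta$ are
smooth, $ds$ is square integrable, $d^*\zeta=0$ and $\|\zeta\|\le C\|d\eta\|$.
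\end{lem}

\begin{proof}
By the inequality in degree $0$, the closure of the space of differentials of
compactly supported sections consists of exact forms. Let $ds$ be the
orthogonal projection of $\eta$ to this closure. Then $\zeta=\eta-ds$ satisfies
$d^*\zeta=0$ and $d\zeta=d\eta$, so that it is smooth, and so is $s$. As $N$ is
complete, the inequality in degree $1$ extends to $\zeta$ by cutting off.
\end{proof}

Finally, we shall pass from geometrically finite groups to degenerate ones by
the following proposition. Part (1) follows from the density theorems of
Bromberg \cite{Bm} and Brock--Bromberg \cite{BB1}, together with
\cite[Theorem~1.1]{BBCM}. Part (2) follows from the latter theorem and
\cite{BCM}, and is used only for Theorem~\ref{bers}.

\begin{prop}\label{approx}
{\rm(1)} A group in $AH(S)$ without parabolic elements, with end invariants
$(\nu_-,\nu_+)$, is a limit of groups $Q(X_k,Y_k)$ with $X_k\to\nu_-$ and
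$Y_k\to\nu_+$. Either sequence can be taken constant if its limit lies in
$\T(S)$.

{\rm(2)} Let $Y_k\in\widehat\T(S)$ have a fixed multicurve $A$ of nodes.
Suppose that on each component $U$ of $S-A$, the structure of $Y_k$ either is
constantly equal to $\nu_U\in\T(U)$ or converges to $\nu_U\in\EL(U)$. Then
$Q(X,Y_k)$ converges to the group with lower end invariant $X$, upper parabolic
curves $A$ and upper end invariants $(\nu_U)$.
\end{prop}

\section{The main theorem}

We write $\ell_\rho(\gamma)$ for the translation length of $\rho(\gamma)$.

\begin{thm}\label{main}
Let $S$ be a closed oriented surface of genus at least two. There is a constant
$c>0$, and for each $L$ a constant $C(L)$, with the following property. Let
$\rho,\rho'\in AH(S)$ have no parabolic elements, and let $(\nu_-,\nu_+)$ and
$(\nu_-',\nu_+')$ be their end invariants. Then $\rho$ and $\rho'$ have lifts
to $SL_2\mathbf{C}$ such that, for every $L$ and every curve $\gamma$ with
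\[
 \ell_\rho(\gamma)\le L\qquad\text{and}\qquad
 n=\min\{(\nu_-\cdot\nu_-')_\gamma,\ (\nu_+\cdot\nu_+')_\gamma\}\ge C(L),
\]
we have $|\tr\rho(\gamma)-\tr\rho'(\gamma)|\le C(L)\,e^{-cn}$.
\end{thm}

We shall describe the plan of the proof. It is enough to compare $Q(X,Y)$ with
$Q(X,Y')$. We shall join $Y$ to $Y'$ by a path in $\widehat\T(S)$ which follows
a geodesic $\alpha_0,\alpha_1,\dots$ of the curve graph. At the $k$th stage we
pinch $\alpha_k$, change the structure on its complement, and open the node
again. We have to show that the effect of this stage on $\gamma$ is
exponentially small in $d_S(\gamma,\alpha_k)$, although the change on the
complement may be arbitrarily large.

In Section~\ref{decay} we show that a small piece of a Beltrami differential
has an effect which decays exponentially with the distance $d_0$ from it. In
Section~\ref{skin} we attach a length to each path which changes only a
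subsurface $U$ bounded by nodes. It is weighted by the thickness of the convex
core of the subgroup $\pi_1(U)$. The other side of this convex core moves when
we deform $U$, but we show that its motion is controlled by the same length. In
Section~\ref{proof} we deduce, by induction on $\xi(U)$, that any two
structures on $U$ are joined by a path of bounded length. The theorem then
follows by summing over the stages.

\section{Infinitesimal deformations and their decay}\label{decay}

Let $\Delta$ be a simply connected hyperbolic domain in the sphere, and
$w\in\Delta$. Choose a M\"obius coordinate $z$ in which a Riemann map from the
unit disc to $\Delta$ taking $0$ to $w$ has the form $z=4u+O(u^3)$. We call it
the \emph{chart at $w$}. It is unique up to rotation, and by Koebe's theorem
$\Delta$ contains $\{|z|<2\}$. Let $B_w$ and $B_w^+$ be the open half-spaces of
$\HH$ over $\{|z|<1\}$ and $\{|z|<2\}$. Let $p_w(\tau)$ be the point at height
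$\tau$ over $z=0$, and put $p_w=p_w(1)$. By Nehari's bound on the Schwarzian
derivative, the chart changes at a bounded rate when $w$ moves at unit
hyperbolic speed. Hence $p_w(\tau)$ then moves at speed at most $C/\tau$, for
$\tau\le1$.

Now let $\Gamma=Q(X,Y)$ with $Y\in\widehat\T(S)$, and let $w$ lie in a
component of the region of discontinuity other than $\Omega_X$. Let $\mu^0$ be
the Beltrami differential equal to $d\bar z/dz$ on $\{|z|<1/2\}$ in the chart
at $w$, and to $0$ elsewhere. Put $\mu_w=\sum_{g\in\Gamma}g_*\mu^0$. If $\psi$
is a holomorphic quadratic differential on $Y$, and $|\psi|(w)$ denotes its
pointwise norm for the hyperbolic metric, the mean value property gives
\begin{equation}\label{mean}
 |\psi|(w)\le C\Big|\int_Y\mu_w\psi\Big|.
\end{equation}

Choose a continuous vector field $V$ on the sphere with $\dbar V=\mu_w$. Then
$g\mapsto V-g_*V\in\g$ is, up to sign, the cocycle tangent to the deformation
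of $\Gamma$ in the direction $\mu_w$. We call a smooth map $F\colon\HH\to\g$ a
\emph{potential} if
\[
 F(gx)-V=g_*(F(x)-V)\qquad\text{for all }g\in\Gamma,\ x\in\HH.
\]
Then $dF$ is a closed $E$--valued $1$--form on $N$. Subtracting a section of
$E$ from a potential gives another potential. Since quasi-conformal
deformations preserve parabolic elements, for each parabolic $g$ there is
$P\in\g$ such that $V-P$ is $g$--invariant. Therefore $dF$ is exact on each
cusp neighbourhood.

Let $B$ be the image of $B_w$ in $N$, and for $x\in N_0$ put $r(x)=d_0(x,B)$.

\begin{prop}\label{potential}
There is a constant $a>0$ with the following property. For each $w$ and each
$m>1$ there is a potential $F$ such that
\[
 |dF|(x)\le C(\epsilon)\,\iota(w)^{-1/2}e^{-2am}
\]
at every point $x$ with $r(x)\ge m$ whose unit ball lies in $N_0$ and at which
the injectivity radius of $N$ is at least $\epsilon$.
\end{prop}

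\begin{proof}
We shall find a constant $R$ and potentials $F_j$, $j\ge0$, such that $dF_j$ is
square integrable on $N-B$, is coclosed on $\{r>jR\}$, and has $L^2$--norm at
most $C2^{-j}\iota(w)^{-1/2}$ on $\{r>jR\}$. This suffices: we take $j$ with
$jR<m-1\le(j+1)R$, put $a=(\log2)/2R$, and apply the interior estimate for
closed and coclosed forms.

\medskip
We first construct $F_0$. For any continuous vector field $V'$ on the sphere,
let $F_{V'}(x)$ be its orthogonal projection to $\g$ with respect to the round
metric seen from $x$. This operation is linear and natural, and it takes
$P\in\g$ to the constant map $P$. Hence $F_V$ is a potential, and $dF_{V'}$
depends only on $\mu=\dbar V'$. We denote it by $\omega_\mu$. Its value at $x$
is the integral of $V'$ against a smooth kernel, and $V'$ can be chosen with
$\|V'\|_{L^1}\le C\|\mu\|_{L^1}$ in the round metric seen from $x$. Thus
\[
 |\omega_\mu|(x)\le C\int|\mu|\,dm_x,
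\]
where $m_x$ is the visual measure. Put $\omega^0=\omega_{\mu^0}$. It follows
that $dF_V=\sum_g g_*\omega^0$, and that
$|\omega^0|(x)\le Ce^{-2d(x,p_w)}$ outside the half-space $B'$ over
$\{|z|<2/3\}$.

Take a smooth function $\chi\colon\HH\to[0,1]$ which is $1$ on $B'$, is
supported in $B_w$, and has bounded differential. Put
\[
 \eta=\sum_{g\in\Gamma}g_*\big((1-\chi)\omega^0\big)
     =dF_V-\sum_{g\in\Gamma}g_*(\chi\omega^0).
\]
This is a smooth form on $N$, equal to $dF_V$ outside $B$. It is square
integrable, because
\[
 \int_N\Big(\sum_g e^{-2d(x,gp_w)}\Big)^2dx
 \le C\sum_g\big(1+d(p_w,gp_w)\big)e^{-2d(p_w,gp_w)},
\]
and the critical exponent of $\Gamma$ is less than $2$ \cite{Su}. We need no
bound on this norm.

We have $d\eta=-\sum_g g_*(d\chi\wedge\omega^0)$. The form $d\chi\wedge\omega^0$
is supported in $B_w$ and has bounded $L^2$--norm on $\HH$. If $gB_w$ meets
$B_w$, then $g$ preserves the component containing $w$ and moves $w$ a bounded
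hyperbolic distance in it. There are at most $C/\iota(w)$ such elements. Hence
$\|d\eta\|\le C\iota(w)^{-1/2}$. Write $\eta=ds+\zeta$ by Lemma~\ref{hodge}.
Then $F_0=F_V-s$ has the required properties, since $dF_0=\zeta$ outside $B$.

\medskip
Next suppose that $F_j$ has been found, and put $\omega=dF_j$. In the
coordinates at a cusp write $y=\operatorname{Im}z$, and consider the blocks
\[
 K_l=\{l\le y\le l+1,\ 1\le t\le4\}\subset N_0,\qquad l\in\mathbf{Z}.
\]
They are all isometric, together with the bundle $E$ over them. Let $D-1$ be
an upper bound for their $d_0$--diameter. By the pigeonhole principle, if $R$
is large there is $k$ such that the shell $\Sigma=\{|r-k|\le D\}$ lies in
$\{jR<r<(j+1)R\}$ and
\begin{equation}\label{shell}
 \|\omega\|_{L^2(\Sigma)}\le CR^{-1/2}\|\omega\|_{L^2(\{r>jR\})}.
\end{equation}
Take a smooth function $\chi\colon N_0\to[0,1]$ with bounded differential,
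equal to $0$ on $\{r\le k-1\}$ and to $1$ on $\{r\ge k+1\}$. We want to extend
$\chi\omega$ over the cusps so that it is closed there.

Fix a cusp, and write $\omega=ds$ on $\{t\ge1\}$. The parallel sections of $E$
over a block are the multiples of $\partial_z$. By the Poincar\'e inequality
there are constants $c_l$ such that $s_l=s-c_l\partial_z$ satisfies
$\|s_l\|_{L^2(K_l)}\le C\|\omega\|_{L^2(K_l)}$. Let $e_l$ be the value of
$\chi$ at $(z,t)=(il,2)$. A bounded neighbourhood of $B$ is relatively compact
in the union of $N$ and its conformal boundary, and so meets $\{t\ge1\}$ in a
relatively compact set. Therefore $e_l=1$ for large $|l|$, and $\omega$ is
square integrable on $\{t\ge1\}$.

Let $b(y)$ be a smooth step function, equal to $0$ for $y\le0$ and to $1$ for
$y\ge1$. Let $b_l(y)=b(y-l)$, and put
\[
 f=\sum_l(e_{l+1}-e_l)b_l,\qquad h=\sum_l(e_{l+1}-e_l)c_lb_l .
\]
These sums are finite. The function $1+f$ goes from $e_l$ to $e_{l+1}$ on
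$[l,l+1]$, and both $f$ and $h'$ have compact support. Let $\theta_1(t)$ be a
cut-off function, equal to $1$ for $t\le4$ and to $0$ for $t\ge5$, and define a
closed form on $\{t\ge1\}$ by
\[
 \omega'=\omega+d\big(\theta_1(t)f(y)s-h(y)\partial_z\big).
\]
It is square integrable. Indeed $\theta_1fs$ has compact support, and
$h'(y)\,dy\otimes\partial_z$ is bounded and supported in a set of finite
volume, as $|dy|=t$ and $|\partial_z|\le C/t$. On $K_l$ we have
\[
 \omega'=(1+f)\omega+(e_{l+1}-e_l)\,db_l\otimes s_l .
\]
Thus $\|\omega'\|_{L^2(K_l)}\le C\|\omega\|_{L^2(K_l)}$. If $K_l$ is not
contained in $\Sigma$, then $\chi$ is constant on it, and $\omega'=\chi\omega$
there.

Let $\theta_2(t)$ be equal to $0$ for $t\le2$ and to $1$ for $t\ge3$. Define
$\eta$ to be $(1-\theta_2)\chi\omega+\theta_2\omega'$ on each region
$\{t\ge1\}$, and $\chi\omega$ elsewhere. It is a smooth square integrable form
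on $N$, equal to $\omega$ on $\{r>k+D\}$. Its differential
\[
 d\eta=(1-\theta_2)\,d\chi\wedge\omega+d\theta_2\wedge(\omega'-\chi\omega)
\]
is supported in $\Sigma$ and has norm at most $C\|\omega\|_{L^2(\Sigma)}$.
Write $\eta=ds'+\zeta$ by Lemma~\ref{hodge}, and put $F_{j+1}=F_j-s'$. Then
$dF_{j+1}$ is square integrable on $N-B$, and equals $\zeta$ on
$\{r>(j+1)R\}$. By \eqref{shell} we have
$\|\zeta\|\le CR^{-1/2}\|\omega\|_{L^2(\{r>jR\})}$, where $C$ does not depend
on $R$. We fix $R$ so that $CR^{-1/2}\le1/2$, which completes the induction.
\end{proof}

The constant $a$ is fixed from now on. The trace of an element $\gamma$ is a
holomorphic function on the stratum of $Y$. Its differential is therefore
$\mu\mapsto\int_Y\mu\psi_\gamma$ for an integrable holomorphic quadratic
differential $\psi_\gamma$ on $Y$.

\begin{cor}\label{trace}
Suppose that a point $p$ is joined to $\gamma p$ by a path of length at most
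$L$ whose unit neighbourhood lies in $\HH_0$. Suppose that along this path the
injectivity radius of $N$ is at least $\epsilon$, and $r\ge m>1$. Then
$|\psi_\gamma|(w)\le C(L,\epsilon)\,\iota(w)^{-1/2}e^{-2am}$.
\end{cor}

\begin{proof}
Take $F$ as in Proposition~\ref{potential}. The cocycle of the vector field
$V-F(p)$ has the value $F(\gamma p)-F(p)$ at $\gamma$. Its norm at $p$ is at
most $C(L)\sup|dF|$, the supremum being taken over the path. Since $\gamma$
moves $p$ at most $L$, the derivative of $\tr\gamma$ in the direction $\mu_w$
has a bound of the same form. Now apply \eqref{mean}.
\end{proof}

\section{Subsurfaces and skinning maps}\label{skin}

We continue to write $\Gamma=Q(X,Y)$. A \emph{domain} of $Y$ is a component $U$
of $S-A$ with $\xi(U)\ge1$, where $A$ is a non-empty subset of the nodes of
$Y$. It may contain other nodes. Fix a lift of $U$ to the universal cover of
$S$. Let $H_U\subset\Gamma$ be its stabiliser, and $\Omega_U$ the union of
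those components of the region of discontinuity of $\Gamma$ which correspond to
the parts of $Y$ in this lift.

The group $H_U$ is a geometrically finite surface group of type $U$, whose
accidental parabolic curves are the nodes in $U$. Its region of discontinuity
consists of $\Omega_U$ and one simply connected invariant component $\Delta_U$.
The hyperbolic surface $\Delta_U/H_U$ defines a point $\sigma_U(Y)\in\T(U)$,
and we call $\sigma_U$ the \emph{skinning map} of $U$. Let $O_U\subset\HH$ be
the closure of the union of all half-spaces over round discs in $\Delta_U$. Its
frontier is the boundary component of the convex hull for $H_U$ which faces
$\Delta_U$. We note three properties.
\begin{enumerate}
\item[(S1)] Every component of the region of discontinuity of $\Gamma$ outside
$\Omega_U$ lies in $\Delta_U$. In particular $\Delta_U$ contains $\Omega_X$,
and contains $g\Omega_U$ for all $g\in\Gamma-H_U$.
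\item[(S2)] If $g\in\Gamma-H_U$, then every element of $H_U\cap gH_Ug^{-1}$ is
trivial or peripheral in $U$. The centraliser in $\Gamma$ of a non-trivial
element of $H_U$ lies in $H_U$.
\item[(S3)] If $W\subset U$ are domains with nested lifts, then
$\Delta_U\subset\Delta_W$ and $O_U\subset O_W$.
\end{enumerate}

The map $\sigma_U$ is continuous on the set of those $Y$ which have $U$ as a
domain. Indeed, if $Y_k\to Y$, the representations converge strongly. A
sequence of elements of $\pi_1(S)$ whose images stay bounded then takes only
finitely many values, and so the subgroups $H_U$ also converge strongly. As the
limit is geometrically finite, their limit sets converge \cite{JM}. Hence the
domains $\Delta_U$ converge in the sense of Carath\'eodory, and so do their
Riemann maps and their quotients.

For $w\in\Omega_U$ we define the \emph{thickness} at $w$ to be
$\delta_U(w)=d_0(B_w,O_U)$. It descends to the part $Y_U$ of $Y$ lying over
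$U$. For a Beltrami differential $\mu$ on $Y_U$ we put
\[
 \|\mu\|_U=\int_{Y_U}|\mu|\,\iota^{-1/2}e^{-a\delta_U}\,dA,\qquad
 \|\mu\|_0=\int_{Y_U}|\mu|\,\iota^{-1/2}\,dA .
\]
By (H4) we have $\|\mu\|_U\le\|\mu\|_0\le C\|\mu\|_\infty$. We shall also use
$\|\mu\|_0$ when $U=S$.

\medskip
Our first aim is to bound the derivative of $\sigma_U$ by $\|\cdot\|_U$. Put
$Z=\Delta_U/H_U$. Let $Z_0$ be the complement in $Z$ of the cusp neighbourhoods
bounded by horocycles of length $1/2$, and $\Delta_0$ its preimage in
$\Delta_U$. For $z\in\Delta_0$, using the charts of $\Delta_U$ and the function
$\iota$ of $Z$, put
\[
 x(z)=p_z(\iota(z)/2)\in O_U .
\]
This map is $H_U$--equivariant, and $|dx|\le C/\iota$ for the hyperbolic metric
of $\Delta_U$. In the next lemma we also allow $U=S$, with $H_S=\Gamma$ and
$\Delta_S=\Omega_X$.

\begin{lem}\label{points}
There are constants $L_1$ and $\epsilon_1>0$, depending only on $S$, such that
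for every $z\in\Delta_0$ some non-peripheral element $h\ne1$ of $H_U$ moves
$x(z)$ at most $L_1$, and the injectivity radius of $N$ at $x(z)$ is at least
$\epsilon_1$.
\end{lem}

\begin{proof}
Through the image of $z$ there passes an essential non-peripheral loop with
$\int ds/\iota\le C$. In a thin collar we take the shortest loop, and elsewhere
we use (H3). This gives $h$.

In the chart at $z$, the disc of radius $c\,\iota(z)$ about the origin is
disjoint from its translates under $H_U$. So is the half-space over it. Hence
$x(z)$ is at a bounded distance from the centre of a ball of definite radius
which embeds in $\HH/H_U$, and every non-trivial element of $H_U$ moves $x(z)$
a definite distance. An element of $\Gamma$ moving $x(z)$ sufficiently little
commutes with $h$ by Margulis' lemma, and so lies in $H_U$ by (S2).
\end{proof}

The constant $\epsilon_0$ played no part in this lemma. We now choose it so
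small that the $(L_1+1)$--ball about any point of injectivity radius at least
$\epsilon_1$ lies in $N_0$.

Let $\varphi$ be a holomorphic quadratic differential on $Z$ with
$\int_Z|\varphi|=1$. A Beltrami differential $\mu$ on $Y_U$ lifts to a
$\Gamma$--invariant one on the sphere, whose restriction to $\Delta_U$
represents $d\sigma_U(\mu)$. Thus $\int_Z\mu\varphi=\int_{Y_U}\mu\psi$, where
$\psi$ is the push-forward of $\varphi$ by the covering
\begin{equation}\label{cover}
 (\Gamma\Omega_U\cap\Delta_U)/H_U\longrightarrow Y_U .
\end{equation}
The differential $\psi$ is holomorphic, and $\int|\psi|\le1$.

\begin{prop}\label{derivative}
We have $|\psi|(w)\le C\iota(w)^{-1/2}e^{-a\delta_U(w)}$ for all
$w\in\Omega_U$. Consequently the Teichm\"uller norm of $d\sigma_U(\mu)$ is at
most $C\|\mu\|_U$.
\end{prop}

\begin{proof}
Fix $w$, and let $m$ be the infimum of $r$ on $x(\Delta_0)$. We claim that
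\begin{equation}\label{half}
 \delta_U(w)\le2m+L_1 .
\end{equation}
Let $x=x(z)$ and $g\in\Gamma$. If $g\in H_U$, then
$\delta_U(w)\le d_0(gB_w,x)$ because $x\in O_U$. If $g\notin H_U$, the element
$h$ of Lemma~\ref{points} is not in $gH_Ug^{-1}$, by (S2). Then
$hgB_w\subset gO_U$ by (S1), and so
\[
 \delta_U(w)\le d_0(gB_w,hgB_w)\le2d_0(gB_w,x)+L_1 .
\]
This proves \eqref{half}.

Suppose first that $m\le1$. Then $\delta_U(w)$ is bounded, and some $x=x(z)$ is
within distance $2$ of some $gB_w$. The point $x$ is also within a bounded
distance of the complement of $gB_w^+$. For if $g\in H_U$ it lies in this
complement, and otherwise $hx$ is near $hgB_w$, which is disjoint from
$gB_w^+$. The planes bounding $gB_w$ and $gB_w^+$ diverge from their common
perpendicular, so that $x$ is within a bounded distance of $gp_w$. Therefore
the injectivity radius of $N$ at $p_w$ is bounded below. Since $w\mapsto p_w$
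is Lipschitz and equivariant, $\iota(w)$ is bounded below as well. The
inequality now follows from $\int|\psi|\le1$.

Suppose next that $m>1$. Take the potential $F$ of
Proposition~\ref{potential}, and let $M$ be the supremum of $|dF|$ on
$x(\Delta_0)$. By Lemma~\ref{points} and \eqref{half}, we have
$M\le C\iota(w)^{-1/2}e^{-a\delta_U(w)}$. In view of \eqref{mean}, it remains
to show that $|\int_Z\mu_w\varphi|\le CM$.

Consider the vector field $\Xi(z)=V(z)-F(x(z))(z)$ on $\Delta_0$. It is
$H_U$--invariant by the definition of a potential. Since the values of $F$ are
holomorphic vector fields, $\mu_w-\dbar\Xi$ is obtained by evaluating the
$\g$--valued form $\dbar(F\circ x)$ at $z$. At the point $z$, the round metric
seen from $x(z)$ is comparable to the hyperbolic metric divided by $\iota(z)$.
Together with $|dx|\le C/\iota$, this gives $|\mu_w-\dbar\Xi|\le CM$.

We have to extend $\Xi$ over the cusps of $Z$. Let $h$ be the peripheral
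generator at a cusp, and choose $P\in\g$ so that $V-P$ is $h$--invariant. Let
$z$ lie in the corresponding lift of the annulus between the horocycles of
lengths $1$ and $1/2$. Then
\[
 (h_*-1)\big(F(x(z))-P\big)=F(hx(z))-F(x(z))
\]
has norm at most $CM$ at $x(z)$. The displacement of $h$ at $x(z)$ is bounded
above and below, so that $F(x(z))-P$ is within $CM$ of the kernel of $h_*-1$.
After adding an element of this kernel to $P$, we therefore have
$|F(x(z))-P|_{x(z)}\le CM$ on the whole annulus. We replace $\Xi$ by
\[
 (V-P)(z)-\theta(z)\,\big(F(x(z))-P\big)(z),
\]
where $\theta$ is a cut-off function going from $1$ to $0$ across the annulus,
and continue it into the cusp as $V-P$.

We thus get a vector field $\Xi$ on $Z$ with $|\mu_w-\dbar\Xi|\le CM$. In a
coordinate in which $h$ is a real translation, a neighbourhood of the puncture
is the quotient of a half-plane. There $\Xi$ grows at most quadratically and
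$\varphi$ decays exponentially. Hence $\int_Z\dbar\Xi\,\varphi=0$ by Stokes'
theorem, and $|\int_Z\mu_w\varphi|\le CM$.
\end{proof}

If $U$ contains no nodes, we can fix $X$ and the part of $Y$ outside $U$, and
regard $\sigma_U$ as a map from $\T(U)$ to itself.

\begin{lem}\label{contraction}
This map is $\kappa$--Lipschitz for the Teichm\"uller metric, where $\kappa<1$
depends only on $S$.
\end{lem}

\begin{proof}
We have to bound $\int|\psi|$ away from $1$. Suppose on the contrary that there
is a sequence of examples with $\int|\psi_k|\to1$. By
Proposition~\ref{derivative} and (H4), there is $\epsilon>0$ such that at least
half of the mass of $\psi_k$ lies in $\{\iota\ge\epsilon\}$. We can thus choose
base points at which both $\iota$ and $|\psi_k|$ are bounded below. Lift to the
unit disc, placing the base point at $0$. Choose non-commuting covering
translations $g_k,h_k$ which move $0$ a bounded distance. They generate a free
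group of rank two.

After passing to a subsequence, $g_k\to g$, $h_k\to h$, and $\psi_k$ converges
locally uniformly to a differential which does not vanish at $0$, $g(0)$ or
$h(0)$. Choose a relatively compact connected open set $G$ containing these
three points, on whose closure the limit has no zeros.

Let $J$ be the fibre of the covering \eqref{cover}. On the disc, $\psi_k$ is a
sum $\sum_{j\in J}\varphi_j$ over the branches, and the integral of
$\sum_j|\varphi_j|-|\psi_k|$ over a fundamental domain tends to $0$. Put
$f_j=\varphi_j/\psi_k$, so that $\sum_jf_j=1$. The projection of $G$ to the
surface has bounded multiplicity. Hence $\sum_j\int_G|f_j|$ is bounded, and
$\sum_j\int_G(|f_j|-\operatorname{Re}f_j)\to0$. From the inequality
$|\operatorname{Im}f|^2\le2|f|(|f|-\operatorname{Re}f)$ we get
$\sum_j\int_G|\operatorname{Im}f_j|\to0$. The interior estimate for conjugate
harmonic functions then gives
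\[
 \sum_j|f_j(g_k0)-f_j(0)|+\sum_j|f_j(h_k0)-f_j(0)|\longrightarrow0 .
\]
The covering translations permute the branches, so that
$f_j(g_k0)=f_{jg_k}(0)$, and similarly for $h_k$.

By (S2), the stabilisers for this action on $J$ are trivial or cyclic. Thus
each component of the $4$--valent graph on $J$ defined by $g_k$ and $h_k$
contains at most one cycle. A set of $q$ vertices spans at most $q$ edges, and
so has at least $2q$ edges leaving it. Applying this to the sets
$\{j:|f_j(0)|>s\}$ and integrating over $s$, we see that the displayed sum is
at least $2\sum_j|f_j(0)|\ge2$. This is a contradiction.
\end{proof}

The last lemma of this section bounds the thickness from below. Its second part
says that thickness adds up when we pass to a smaller subsurface. It is for the
sake of this that we have measured distances outside the cusps.

\begin{lem}\label{width}
Let $U$ be a domain of $Y$, let $\alpha$ be a curve in $U$, and put
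$n=d_U(\alpha,\sigma_U(Y))$.
\begin{enumerate}
\item If $U$ contains no nodes and $\alpha$ has length at most $L$ on $Y_U$,
then $\delta_U\ge cn-C(L)$ on $Y_U$.
\item If $\alpha$ is a node and $W$ is a component of $U-\alpha$ with
$\xi(W)\ge1$, then $\delta_U\ge\delta_W+cn-C$ on $Y_W$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a path of length $l$ in $\HH_0$ from $B_w$ to $O_U$, and prolong it by
unit length into the interior of $O_U$. Let $\lambda$ be its image in
$\HH/H_U$. Each surface $f_t$ of Proposition~\ref{sweep} has algebraic
intersection number $\pm1$ with $\lambda$. Peripheral loops through points of
$\lambda$ have length bounded below. So by (H3) there is a constant $L_2$ such
that, for each $t$, some curve is represented by a loop of $g_t$--length at
most $L_2$ whose image meets $\lambda$.

Let $\mathcal A$ be the set of curves represented in $\HH/H_U$ by loops of
length at most $L_2$ which meet $\lambda$. By Margulis' lemma and a packing
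argument, the elements moving a given point at most $L_2+2$ either lie in one
cyclic group or are bounded in number. Hence $\mathcal A$ has at most $C(l+1)$
elements. The closed sets $\{t:\ell_{g_t}(\beta)\le L_2\}$ for
$\beta\in\mathcal A$ cover $[0,1]$. By connectedness and (H2), we get
$d_U(g_0,g_1)\le C(l+1)$. Sullivan's theorem and (H2) now give
$n\le Cl+C(L)$.

(2) Consider a path in $\HH_0$ from $B_w$ to $O_U$, where $w\in\Omega_W$. By
(S3) it has a first point $p$ in $O_W$, which lies on $\partial O_W$. The part
before $p$ has length at least $\delta_W(w)$. We have to show that the length
$l$ of the part after $p$ satisfies $n\le C(l+1)$.

Let $\epsilon_2$ be the constant given by Margulis' lemma for $L_0$. The
hyperbolic surface $\partial O_W/H_W$ has a cusp corresponding to $\alpha$, and
$p$ lies at a bounded depth in any of its cusps since $p\in\HH_0$. The
components of its thick part have bounded diameter. Therefore, within a bounded
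distance of $p$ on this surface, there is a point $p'$ which is moved less than
$\epsilon_2$ by an element representing a curve $\beta$, where $\beta$ is
either $\alpha$ or a curve in $W$. In particular $d_U(\alpha,\beta)\le1$. We
thus have a path from $p'$ to the interior of $O_U$, of length at most $l+C$,
along which the displacement of the peripheral elements of $H_U$ is bounded
below.

Now open slightly all the nodes inside $U$. By strong convergence and the
continuity of $\sigma_U$, the properties of this path persist, and $n$ changes
by a bounded amount. So we may assume that $H_U$ is quasi-Fuchsian. Prolong the
path backwards along the perpendicular from $p'$ to the axis of $\beta$. Let
$\lambda$ be the resulting path in $\HH/H_U$. Its initial point lies in the
convex core, so there is a last time $t_0$ at which $f_t$ passes through this
point. For $t>t_0$, the algebraic intersection number of $f_t$ with $\lambda$
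equals that of $f_1$, which is $\pm1$. Thus $f_t$ meets $\lambda$ for all
$t\in[t_0,1]$.

If $f_t$ meets the added segment, as it does at $t_0$, then the loop given by
(H1) at the point of intersection represents $\beta$, by the choice of
$\epsilon_2$. This segment therefore contributes only the curve $\beta$ to the
count made in (1), whatever its length. Applying that count to $[t_0,1]$, we
obtain $d_U(\beta,g_1)\le C(l+1)$, and hence $n\le C(l+1)$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

Fix $X\in\T(S)$; none of the constants below depends on it. Let $U$ be $S$ or a
domain. By a \emph{$U$--path} we mean a path in $\widehat\T(S)$ which is
constant outside $U$, keeps the boundary curves of $U$ as nodes, and is a
concatenation of finitely many arcs whose interiors are $C^1$--paths in single
strata. We represent its velocity by Beltrami differentials $\mu_t$ on the part
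over $U$. If $U$ is a domain, its \emph{$U$--length} is the upper integral
$\int\|\mu_t\|_U\,dt$. Proposition~\ref{derivative} and the continuity of
$\sigma_U$ give
\begin{equation}\label{move}
 d_\T(\sigma_U(Y),\sigma_U(Y'))\le C\cdot(\text{$U$--length})
\end{equation}
for every $U$--path from $Y$ to $Y'$.

\begin{prop}\label{bounded}
Let $Y,Y'\in\widehat\T(S)$ have $U$ as a domain. Suppose that they agree
outside $U$ and have no nodes in $U$. Then they are joined by a $U$--path of
$U$--length at most $C$.
\end{prop}

We first describe the pieces from which our paths are made. Let $U$ be $S$ or a
domain, and assume that Proposition~\ref{bounded} holds for all domains $W$
with $\xi(W)<\xi(U)$. This assumption is empty if $\xi(U)=1$.

Let $Y$ have no nodes in $U$, and let $\alpha$ be a curve in $U$ of length at
most $L_0$ on $Y$. Then $Y$ contains a cylinder about $\alpha$ which is
conformal to a flat one of circumference $1$ and of a definite height $m_0$.
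Let $Y^m$, for $m\ge m_0$, be obtained by lengthening this cylinder to height
$m$. The length of $\alpha$ on $Y^m$ is at most $\pi/m_0$. As $m\to\infty$, the
surface $Y^m$ converges in $\widehat\T(S)$ to one with a node at $\alpha$. We
call this the \emph{pinching path}.

Its velocity is represented by a Beltrami differential $\mu_m$ supported on the
middle third of the cylinder, with $|\mu_m|\le C/m$. There the density
$\varrho$ of the hyperbolic metric with respect to the flat one is at most
$C/m$ by the Schwarz lemma. By Koebe's theorem, applied to an embedded flat
disc of definite radius, we also have $\iota\ge c\varrho$. Hence
\[
 \|\mu_m\|_0\le\frac Cm\int\varrho^{3/2}\,dA_{\mathrm{flat}}\le Cm^{-3/2},
 \qquad\text{and so}\qquad\int_{m_0}^\infty\|\mu_m\|_0\,dm\le C .
\]

Suppose that $Y'$ agrees with $Y$ outside $U$, has no nodes in $U$, and also
gives $\alpha$ length at most $L_0$. We define the \emph{passage along
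$\alpha$} from $Y$ to $Y'$ as follows. First follow the pinching path from $Y$.
Next, for each of the at most two components $W$ of $U-\alpha$ with
$\xi(W)\ge1$, follow a $W$--path given by Proposition~\ref{bounded}, so as to
reach the end of the pinching path from $Y'$. Finally follow that path
backwards. We define the \emph{speed} of the passage to be $\|\mu_t\|_0$ on the
two pinching paths, and $\|\mu_t\|_W$ on the $W$--path. The integral of the
speed over a passage is at most $C$. If $U$ is a domain, the two parts of
Lemma~\ref{width} show that at each time
\begin{equation}\label{gain}
 \|\mu_t\|_U\le C\exp\big(-c\,d_U(\alpha,\sigma_U(Y_t))\big)\cdot(\text{speed}).
\end{equation}

Now let $Y,Y'$ be any two points which agree outside $U$ and have no nodes in
$U$. Take a geodesic $\alpha_0,\dots,\alpha_q$ in the curve graph of $U$ from
the shortest curve of $Y_U$ to that of $Y'_U$. Put $Y^{(0)}=Y$ and
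$Y^{(q+1)}=Y'$. For $1\le k\le q$, use (H1) to choose $Y^{(k)}$, agreeing with
$Y$ outside $U$, on which both $\alpha_{k-1}$ and $\alpha_k$ have length at
most $L_0$. The concatenation of the passages along $\alpha_k$ from $Y^{(k)}$
to $Y^{(k+1)}$ will be called a \emph{standard path} from $Y$ to $Y'$.

\begin{proof}[Proof of Proposition~\ref{bounded}]
We argue by induction on $\xi(U)$, so that standard paths in $U$ are available.
As the part outside $U$ is fixed, we identify $Y$ with the point $Y_U$ of
$\T(U)$.

Put $Z=\sigma_U(Y)$, and follow a standard path $Y_t$ from $Y$ to $Z$. Then
$d_U(\alpha_k,Z)=q-k$. As long as $\sigma_U(Y_t)$ remains within Teichm\"uller
distance $1$ of $Z$, we have $d_U(\alpha_k,\sigma_U(Y_t))\ge q-k-C$. During
this time the $k$th passage contributes at most $Ce^{-c(q-k)}$ to the
$U$--length, by \eqref{gain}. By \eqref{move}, it moves $\sigma_U$ at most
$C'e^{-c(q-k)}$, for some $C'$ depending only on $S$. Choose $q_0$ so that
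\[
 C'\sum_{j\ge q_0}e^{-cj}<1 .
\]
By continuity, $\sigma_U(Y_t)$ cannot reach distance $1$ from $Z$ during the
passages with $q-k\ge q_0$. These passages therefore have bounded total
$U$--length. There remain at most $q_0$ passages, and each has bounded
$U$--length by \eqref{gain}. Thus $Y$ is joined to $Z$ by a $U$--path of
bounded $U$--length.

It now follows from \eqref{move} that
$d_\T(Z,\sigma_U(Z))=d_\T(\sigma_U(Y),\sigma_U(Z))\le C$. By
Lemma~\ref{contraction}, the map $\sigma_U$ has a unique fixed point $Y_*$, and
$d_\T(Z,Y_*)\le C/(1-\kappa)$. Since $\|\mu\|_U\le C\|\mu\|_\infty$, the
Teichm\"uller geodesic from $Z$ to $Y_*$ has bounded $U$--length. We have thus
joined $Y$ to $Y_*$ by a $U$--path of bounded $U$--length. The same applies to
$Y'$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first treat the case when $\rho=Q(X,Y)$ and $\rho'=Q(X,Y')$ are
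quasi-Fuchsian with the same lower end invariant, and $Y\ne Y'$. Take a
standard path $Y_t$ from $Y$ to $Y'$, with $U=S$, and put
$n_k=d_S(\gamma,\alpha_k)$. Then $n_k\ge n$ for all $k$. We claim that if $n$
is large in terms of $L$, then at every time in the $k$th passage at which
$\gamma$ has length at most $L+1$ in $Q(X,Y_t)$, we have
\begin{equation}\label{claim}
 \Big|\frac{d}{dt}\tr\gamma\Big|\le C(L)\,e^{-cn_k}\cdot(\text{speed}).
\end{equation}

Let $\Gamma=Q(X,Y_t)$. All nodes of $Y_t$ are within distance $1$ of
$\alpha_k$, so $\gamma$ is not parabolic. Take a pleated surface realising
$\gamma$ \cite{Th1}, and let $\Sigma\subset\HH$ be the image of its universal
cover. This is a connected $\Gamma$--invariant subset of the convex hull. By
(H1) and (H2), through each point of the pleated surface there is a loop of
length at most $L_0$ representing a curve within distance $C(L)$ of $\gamma$.

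Let $w$ be a point over the support of $\mu_t$. On a pinching path, let $\Pi$
be the boundary component of the convex hull for $\Gamma$ facing $Y_t$. On a
$W$--path, take $w\in\Omega_W$ and let $\Pi=\partial O_W$. In both cases,
through each point of the image of $\Pi$ in $N$ there is a loop of length at
most $L_0$ representing a curve within a bounded distance of $\alpha_k$. In the
first case this follows from Sullivan's theorem. In the second, the loop given
by (H1) is a curve in $W$ or $\alpha_k$ itself. The same is true of the points
of $N-N_0$. By Proposition~\ref{bb},
\begin{equation}\label{far}
 d(\Sigma,\Pi)\ge cn_k-C(L),\qquad d(\Sigma,\HH-\HH_0)\ge cn_k-C(L).
\end{equation}

In particular $\Sigma$ is disjoint from $\Pi$. Moreover $\Pi$ separates it from
$B_w$. On a pinching path this is clear. On a $W$--path, the connected set
$\Delta_W$ contains more than one component of the region of discontinuity of
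$\Gamma$ by (S1), and so contains a limit point of $\Gamma$. As $\Sigma$
accumulates at every limit point, it meets $O_W$, and hence lies in $O_W$.

At a point $p$ on the boundary of the standard collar of $\gamma$ in the
pleated surface, there are a loop representing $\gamma$ and a loop not
commuting with it, both of length at most $C(L)$. By Margulis' lemma, the
injectivity radius of $N$ along the first loop is bounded below in terms of
$L$. By \eqref{far}, the unit neighbourhood of this loop lies in $N_0$. Every
path from $B_w$ to $\Sigma$ crosses $\Pi$, so that on the loop we have
\[
 r\ge cn_k-C(L)\quad\text{on a pinching path},\qquad
 r\ge\delta_W(w)+cn_k-C(L)\quad\text{on a $W$--path}.
\]
We apply Corollary~\ref{trace} to this loop, multiply by $|\mu_t|$ and
integrate over $w$. This proves \eqref{claim}.

Let $n_*=n_{k_*}\ge n$ be the least of the $n_k$. Since the $\alpha_k$ form a
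geodesic, we have $n_k\ge\max\{n_*,|k-k_*|-n_*\}$. Therefore
\[
 \sum_k e^{-cn_k}\le C(n_*+1)e^{-cn_*}\le Ce^{-cn/2}.
\]
The integral of the speed over each passage is bounded. So \eqref{claim} shows
that, as long as the length of $\gamma$ has remained at most $L+1$, its trace
has changed by at most $C(L)e^{-cn/2}$. The length is a proper continuous
function of the trace. Hence if $n$ is large in terms of $L$, the length never
reaches $L+1$, and the estimate holds along the whole path. This proves the
theorem in the present case, and shows also that
$\ell_{\rho'}(\gamma)\le L+1$.

The two ends play symmetric roles. Passing from $Q(X,Y)$ to $Q(X,Y')$, and then
to $Q(X',Y')$, we obtain the theorem for all quasi-Fuchsian groups, with the
lifts fixed in Section~2.

In general, approximate $\rho$ and $\rho'$ by groups $Q(X_k,Y_k)$ and
$Q(X'_k,Y'_k)$ as in Proposition~\ref{approx}(1), and pass to subsequences so
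that the lifts converge. For large $k$, the length of $\gamma$ in $Q(X_k,Y_k)$
is at most $L+1$. By the hyperbolicity of the curve graph, the lower limits of
$(X_k\cdot X'_k)_\gamma$ and $(Y_k\cdot Y'_k)_\gamma$ are at least $n-C$. We
apply the quasi-Fuchsian case and let $k\to\infty$.
\end{proof}

\section{H\"older continuity of degenerate groups}

Recall that a visual metric on $\EL(U)$ is a metric comparable to
$e^{-b(\lambda\cdot\lambda')_o}$ for some $b>0$ and some base curve $o$. The
character variety of $\pi_1(S)$ is smooth near $AH(S)$. We give it a Riemannian
metric there, and denote the distance by $\dist$. The choice does not matter,
since we shall only work on compact sets.

\begin{cor}\label{double}
The doubly degenerate group with ending laminations $(\lambda_-,\lambda_+)$ is
a locally H\"older continuous function of $(\lambda_-,\lambda_+)$ for any
visual metric on $\EL(S)$. The exponent depends only on $S$ and the visual
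metric.
\end{cor}

\begin{proof}
The coordinate ring of the $SL_2\mathbf{C}$--character variety is finitely
generated, and is spanned by products of traces of simple closed curves
\cite{CM}. Hence the traces of finitely many curves $\gamma_1,\dots,\gamma_m$
embed this variety in $\mathbf{C}^m$. Gromov products based at these curves
differ by bounded amounts from those based at $o$.

Fix a doubly degenerate group $\rho_0$, and let $L$ be greater than all
$\ell_{\rho_0}(\gamma_i)$. By Theorem~\ref{main}, the groups whose ending
laminations are sufficiently close to those of $\rho_0$ lie in a small
neighbourhood of $\rho_0$, and give each $\gamma_i$ length at most $L$. We
apply the theorem again to two such groups $\rho,\rho'$ and to each $\gamma_i$,
and get
\[
 \dist(\rho,\rho')\le C(\rho_0,o)\big(e^{-c(\lambda_-\cdot\lambda_-')_o}
 +e^{-c(\lambda_+\cdot\lambda_+')_o}\big).\qedhere
\]
\end{proof}

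We turn to the Bers slice $\{Q(X,Y):Y\in\T(S)\}$, whose closure is compact. A
group in this closure has a multicurve $A$ of parabolic curves, possibly empty,
and an end invariant $\nu_U\in\T(U)\cup\EL(U)$ for each component $U$ of $S-A$
with $\xi(U)\ge1$. We denote it by $Q(X,\nu)$, where $\nu=(\nu_U)$. The groups
with a given $A$ form what we call a stratum of the closure.

\begin{thm}\label{bers}
Fix $X$, a multicurve $A$, and a curve $o_U$ in each component $U$ of $S-A$
with $\xi(U)\ge1$. Then there is a constant $K$, depending on these data, such
that
\[
 \dist\big(Q(X,\nu),Q(X,\nu')\big)\le K\sum_U e^{-c(\nu_U\cdot\nu_U')_{o_U}}
\]
for all $\nu,\nu'$ in the stratum of $A$. The constant $c$ depends only on $S$.
\end{thm}

\begin{proof}
In this proof $K$ denotes various constants depending on the fixed data. If $A$
is empty, the result follows from Theorem~\ref{main} and compactness, as the
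curves $\gamma_i$ above have bounded length on the closure of the Bers slice.
Suppose that $A$ is not empty. By Proposition~\ref{approx}(2) and the triangle
inequality, we may assume that $\nu$ and $\nu'$ are given by points
$Y,Y'\in\widehat\T(S)$ which agree outside one component $U$. By compactness we
may also assume that $n=(Y_U\cdot Y'_U)_{o_U}$ is large.

Take a standard path $Y_t$ in $U$ from $Y$ to $Y'$, and put
$n_k=d_U(o_U,\alpha_k)\ge n$. Since $\Omega_X\subset\Delta_U$, the Schwarz
lemma shows that the length of $o_U$ on $\sigma_U(Y_t)$ is at most its length
on $X$. Hence $d_U(o_U,\sigma_U(Y_t))\le K$ for all $t$. By \eqref{gain}, the
$k$th passage has $U$--length at most $Ke^{-cn_k}$. Summing as in the proof of
Theorem~\ref{main}, we see that the whole path has $U$--length at most
$Ke^{-cn/2}$. By Lemma~\ref{width}, we also have $\delta_U>1$ on the support of
$\mu_t$.

Represent $\gamma_i$ by its closed geodesic on $X$, lift it to $\Omega_X$, and
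apply the map $x$ of Lemma~\ref{points} for the whole surface $S$. We get a
path of length at most $K$ from a point $p$ to $\gamma_ip$. Its unit
neighbourhood lies in $\HH_0$, and the injectivity radius along it is at least
$\epsilon_1$. It lies in half-spaces over discs in $\Omega_X$, hence in every
translate of $O_U$ by (S1). Thus $r\ge\delta_U(w)$ on it. By
Corollary~\ref{trace}, the derivative of $\tr\gamma_i$ is at most
$K\|\mu_t\|_U$ in modulus. Integrating along the standard path, we obtain the
theorem.
\end{proof}

We conclude by showing that no rate faster than exponential is possible, even
in a single Bers slice. A pseudo-Anosov mapping class $\phi$ acts on the curve
graph with quasi-geodesic orbits \cite{MM1}, so that the Gromov product
$(\phi^nY\cdot\phi^{n+1}Y)_o$ grows linearly in $n$. By Theorem~\ref{bers}, the
distance in the following proposition is therefore bounded above by a
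decreasing exponential.

\begin{prop}\label{sharp}
For $X,Y\in\T(S)$ and a pseudo-Anosov mapping class $\phi$, there is $K>1$ such
that $\dist\big(Q(X,\phi^nY),Q(X,\phi^{n+1}Y)\big)\ge K^{-n-1}$ for all
$n\ge0$.
\end{prop}

\begin{proof}
By the double limit theorem \cite{Th2} and the compactness of the closures of
Bers slices, the groups $Q(\phi^{-i}X,\phi^jY)$ with $i,j\ge0$ lie in a compact
subset of $AH(S)$. The action of $\phi^{-1}$ on the character variety is
Lipschitz on this set. Its $n$th iterate takes our two groups to
$Q(\phi^{-n}X,Y)$ and $Q(\phi^{-n}X,\phi Y)$, and all the intermediate images
lie in this set. The last two groups belong to the Bers slices with upper end
invariants $Y$ and $\phi Y$. The closures of these slices are disjoint compact
sets, so the distance between the two groups is bounded below independently of
$n$. The proposition follows.
\end{proof}

\end{document}
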